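\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Hol}{\mathcal B}
\newcommand{\Poi}{\mathcal P}
\newcommand{\gap}{\mathsf m}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BMS}{\mathrm{BMS}}
\newcommand{\BR}{\mathrm{BR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\osc}{osc}
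\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Haar local mixing for the full Weyl chamber action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense discrete subgroup of a connected semisimple real algebraic group $G$.
We prove Haar and Bowen-Margulis-Sullivan local mixing on $\Ga\backslash G/M$ under a single growth condition: the elements with no aligned factorization into two regular elements grow exponentially more slowly than $\Ga$.
No regularity, transversality or symbolic coding is assumed.
The same condition gives a local limit theorem for the full Cartan projection, and analyticity and strict concavity of Quint's growth indicator.
We verify it on an open cone of directions for every Zariski dense Anosov subgroup, of any type, and for every group dividing a non-symmetric irreducible properly convex domain.
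The second class contains groups that are not transverse for any choice of roots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a homogeneous space of infinite volume, local mixing identifies the leading term of correlations of compactly supported functions. In rank one, the basic result is due to Roblin \cite{Ro}. In higher rank, local mixing of the Weyl chamber action was proved for Ping-Pong groups by Thirion \cite{Thi}, for Borel Anosov groups by Sambarino \cite{Sam} and Chow-Sarkar \cite{CS}, and for several classes of relatively Borel Anosov groups by Kim-Oh-Pan \cite{KOP}. The passage to Haar measure is in \cite{ELO1}. In all these cases, every simple root of the Cartan projection tends to infinity along the group.

When only the roots in a subset $\theta$ are controlled, Edwards-Lee-Oh \cite{ELO2,ELO3} work with a partial Weyl chamber action. For $\theta$-transverse groups, they deduce Haar local mixing and counting for the partial Cartan projection from a Bowen-Margulis-Sullivan (BMS) local mixing hypothesis, which holds for $\theta$-Anosov groups. This discards the remaining Cartan coordinates, so it gives no asymptotics for matrix coefficients of $L^2(\Ga\backslash G)$. For the full action of a non-Borel Anosov group, the strongest results we know are those of Kim-Zimmer \cite{KZ}, who construct BMS measures and prove their ergodicity.

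We prove local mixing for the full action. The argument applies to arbitrary Zariski dense discrete subgroups, and the mixing hypothesis is replaced by a growth condition that can be checked directly.

\subsection*{The Weyl chamber action}

Let $G=K\exp(\fa^+)K$ be a connected semisimple real algebraic group of rank $r=\dim\fa\ge1$. Let $\mu:G\to\fa^+$ be the Cartan projection, $\Pi$ the set of simple roots, $\omega_\alpha$ the fundamental weights, $\ii$ the opposition involution, and $2\rho$ the sum of the positive roots with multiplicity. Let $M$ be the centralizer of $\fa$ in $K$, and $\F=K/M$ the Furstenberg boundary. Throughout the paper,
$$\text{$\Ga<G$ is a Zariski dense discrete subgroup.}$$
The elements $a_v=\exp v$, $v\in\fa$, act on $\Ga\backslash G/M$ on the right and preserve Haar measure $dx$.

Let $\mathcal L$ be the limit cone of $\Ga$ and $\psi_\Ga$ its growth indicator. A form $\psi\in\fa^*$ is \emph{tangent} if $\psi\ge\psi_\Ga$ with equality at some nonzero vector. For $g,h\in G$, set
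$$
\ell(g)=2\rho(\mu(g)),\qquad \gap(g)=\min_{\alpha\in\Pi}\alpha(\mu(g)),\qquad \delta(g,h)=\ell(g)+\ell(h)-\ell(gh).
$$
Thus $\ell$ is a length, $\gap$ measures the distance from the walls, and $\delta\geq0$ measures the cancellation in a product. For $R\ge4$, let $\Ga_R$ be the set of $\ga\in\Ga$ that have no factorization
$$
\ga=gh,\qquad g,h\in\Ga,\qquad \delta(g,h)\le R,\qquad \gap(g),\gap(h)\ge5R.
$$

\begin{Def}\label{def.gap}
A tangent form $\psi$ has a \emph{critical gap} if, for some $R\ge4$ and $\e>0$,
$$\sum_{\ga\in\Ga_R}e^{-\psi(\mu(\ga))+\e\ell(\ga)}<\infty.$$
\end{Def}

The sum over all of $\Ga$ diverges for every $\e>0$. The definition is modeled on strong positive recurrence in negative curvature \cite{ST}. For transverse groups and partial Cartan projections, related conditions appear in \cite{Wen,KOZ}.

\subsection*{From a critical gap to local mixing}

We first describe the direction and the measures attached to $\psi$.

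\begin{theorem}[The growth indicator]\label{thm.gi}
Suppose that $\psi$ has a critical gap.
\begin{enumerate}
\item The nonzero vectors at which $\psi=\psi_\Ga$ form a single ray $\R_{>0}u$, and $u\in\inte\mathcal L$.
\item The function $\psi_\Ga$ is real analytic near $u$, and $Q_u(v):=-\frac12D^2\psi_\Ga(u)(v,v)$ is positive definite on $\ker\psi$.
\item There is a unique $(\Ga,\psi)$-conformal measure $\nu$ on $\F$, and a unique $(\Ga,\psi\circ\ii)$-conformal measure $\nu_\ii$.
\end{enumerate}
The set $\mathcal C_\Ga$ of all vectors $u$ arising in this way is an open cone in $\fa$.
\end{theorem}

Let $m^{\BMS}$, $m^{\BR}$ and $m^{\BR_*}$ be the BMS, Burger-Roblin and dual Burger-Roblin measures associated to $\nu$ and $\nu_\ii$; see Section \ref{sec.mix}.

\begin{theorem}[Local mixing]\label{thm.mix}
Let $u\in\mathcal C_\Ga$, with tangent form $\psi$. There exists $\kappa_u>0$ such that, for every $v\in\ker\psi$ and $f_1,f_2\in C_c(\Ga\backslash G/M)$, with $v_t=tu+\sqrt t\,v$,
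\begin{align*}
\lim_{t\to\infty}t^{\frac{r-1}2}e^{(2\rho-\psi)(v_t)}\int f_1(xa_{v_t})f_2(x)\,dx&=\kappa_ue^{-Q_u(v)}m^{\BR}(f_1)\,m^{\BR_*}(f_2),\\
\lim_{t\to\infty}t^{\frac{r-1}2}\int f_1(xa_{v_t})f_2(x)\,dm^{\BMS}(x)&=\kappa_ue^{-Q_u(v)}m^{\BMS}(f_1)\,m^{\BMS}(f_2).
\end{align*}
\end{theorem}

\subsection*{Counting Cartan projections}

For $g=k\exp(\mu(g))k'$, put $\xi_g=kM\in\F$ and $\eta_g=\xi_{g^{-1}}$. Theorem \ref{thm.mix} is deduced from the following.

\begin{theorem}[Local limit theorem]\label{thm.llt}
In the notation of Theorem \ref{thm.mix}, for every $\Phi\in C_c(\F\times\F\times\fa)$,
\begin{multline*}
\lim_{t\to\infty}t^{\frac{r-1}2}e^{-t\psi_\Ga(u)}\sum_{\ga\in\Ga}\Phi(\xi_\ga,\eta_\ga,\mu(\ga)-v_t)\\
=\kappa_ue^{-Q_u(v)}\int\Phi(\xi,\eta,y)e^{\psi(y)}\,d\nu(\xi)\,d\nu_\ii(\eta)\,dy.
\end{multline*}
\end{theorem}

In particular, for every ball $B\subset\fa$, the number of $\ga\in\Ga$ with $\mu(\ga)\in tu+B$ is asymptotic to a positive multiple of $t^{-(r-1)/2}e^{t\psi_\Ga(u)}$.

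\subsection*{Applications}

The next theorem makes these results unconditional for two classes of groups. A $\theta$-Anosov group is also $(\theta\cup\ii\theta)$-Anosov, so there is no loss in taking $\theta=\ii\theta$.

\begin{theorem}\label{thm.ex}
Assume one of the following.
\begin{enumerate}
\item $\Ga<G$ is a Zariski dense $\theta$-Anosov subgroup, where $\emptyset\ne\theta=\ii\theta\subset\Pi$.
\item $\Ga<\SL_d(\R)$ is discrete and acts cocompactly on a non-symmetric irreducible properly convex domain in $\PP(\R^d)$, and $\theta=\{\alpha_1,\alpha_{d-1}\}$.
\end{enumerate}
Then every tangent form
\begin{equation}\label{eq.sign}
\psi=\sum_{\alpha\in\Pi}c_\alpha\omega_\alpha\qquad\text{with}\quad c_\alpha\le0\ \text{ for all }\alpha\notin\theta
\end{equation}
has a critical gap. Such forms exist, so Theorems \ref{thm.gi}, \ref{thm.mix} and \ref{thm.llt} hold on a nonempty open cone of directions.
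\end{theorem}

The forms considered in \cite{ELO2,KZ} are those with $c_\alpha=0$ outside $\theta$. For these forms and Anosov groups, uniqueness of the conformal measure is due to Kim-Zimmer \cite{KZ}, who also prove that $\psi$ is an extreme point of $\{\phi\in\fa^*:\phi\ge\psi_\Ga\}$. Theorem \ref{thm.ex} adds local mixing and analyticity, and shows that the direction of tangency never lies on a wall. For $\theta=\Pi$ it gives $\mathcal C_\Ga=\inte\mathcal L$, recovering local mixing on $\Ga\backslash G/M$ for Borel Anosov groups without a Markov coding.

Case (2) includes Benoist's non-strictly convex examples in $\SL_4(\R)$ \cite{Ben4}. They contain diagonalizable copies of $\mathbb Z^2$, which have infinitely many elements within bounded distance of each wall. These groups are therefore not $\theta'$-transverse for any $\theta'$. For their Hilbert geodesic flow, mixing and counting were studied by Blayac \cite{Bla}.

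Theorem \ref{thm.ex} does not assert a gap for every tangent form. In particular, for $\theta\ne\Pi$ we make no claim at the direction of maximal Riemannian growth.

\subsection*{Proof strategy and organization}

Section \ref{sec.pre} collects linear estimates. Section \ref{sec.fac} shows that a critical gap forces almost every element to have linearly many aligned factorizations. This is analogous to the mass gap of Ornstein-Zernike theory \cite{CIV}.

The main difficulty is that these factorizations need not be nested, so there is no unique decomposition into irreducible pieces. We avoid choosing one. Given a flag, we list the elements of $\Ga$ whose shadows contain it, accept each with probability at most $1/2$, and stop at the first acceptance. This defines a transfer operator $L_z$ on $\F$. In Section \ref{sec.op} we prove that the Poincar\'e series $\Poi_z$ satisfies an approximate renewal equation
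$$\Poi_z\circ(I-L_z)=T_z,$$
where $T_z$ is holomorphic beyond the critical hypersurface. Section \ref{sec.spec} describes the spectrum of $L_z$, by methods close to \cite{GL}, and proves Theorem \ref{thm.gi}. Section \ref{sec.mix} proves Theorems \ref{thm.llt} and \ref{thm.mix}. The Fourier argument there is that of multidimensional renewal theory \cite{Bab}.

Section \ref{sec.cc} proves Theorem \ref{thm.ex}, treating both cases through convex projective geometry. It adapts the contraction argument of Furstenberg and Guivarc'h-Raugi \cite{GR}, with averages over shadows in place of martingales. A replacement of this kind is also used in \cite{KZ}.

\section{Cartan projections and Patterson-Sullivan measures}\label{sec.pre}

Let $P=MAN$ be the minimal parabolic subgroup, so that $\F=G/P$. Put $e^+=P$ and $e^-=w_0P$, where $w_0\in K$ represents the longest Weyl element. The Iwasawa cocycle is defined by $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. If $g=k\exp(\mu(g))k'$ and $\gap(g)>0$, then $\xi_g=ke^+$ and $\eta_g=k'^{-1}e^-$ do not depend on the decomposition. Otherwise we fix a choice of $\xi_g$. Constants $C,c>0$ may change from line to line.

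\subsection*{Linear estimates}
We use the following facts from \cite[Chapter 6]{BQ}. Consider an irreducible representation of $G$ whose highest weight $\chi$ has a one-dimensional weight space. Each $\xi\in\F$ determines a line in it. For a suitable Euclidean norm and a unit vector $v$ in that line,
$$\log\|g\|=\chi(\mu(g)),\qquad\log\|gv\|=\chi(\sigma(g,\xi)).$$
The logarithm of the ratio of the first two singular values of $g$ is the minimum of $\alpha(\mu(g))$ over those $\alpha$ for which $\omega_\alpha$ occurs in $\chi$. Some positive multiple of each $\omega_\alpha$ is such a highest weight.

Let $V$ be the representation of highest weight $2\rho$, generated by $\bigwedge^{\dim N}\operatorname{Lie}(N)$. In $V$ we have $\|g\|=\|g^{-1}\|=e^{\ell(g)}$, and the singular value ratio is $e^{\gap(g)}$. We embed $\F$ in $\PP(V)$ and let $d$ be the sine of the angle. For nonzero $a,b\in\End V$, put
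$$\delta(a,b)=\log\frac{\|a\|\,\|b\|}{\|ab\|}\in[0,\infty].$$
This extends the earlier definition. If $b$ has rank one, $\delta(a,b)$ depends on $b$ only through its image. This defines $\delta(a,\xi)$ for $\xi\in\F$, and $\delta(g,\xi)=2\rho(\mu(g)-\sigma(g,\xi))$. Whenever $abc\ne0$,
\begin{equation}\label{eq.coc}
\delta(a,b)+\delta(ab,c)=\delta(b,c)+\delta(a,bc).
\end{equation}
Each $\omega_\alpha$ is nonnegative on $\mu(g)+\mu(h)-\mu(gh)$ and on $\mu(g)-\sigma(g,\xi)$. Since $2\rho$ is a positive combination of the $\omega_\alpha$,
\begin{equation}\label{eq.add}
\|\mu(g)+\mu(h)-\mu(gh)\|\le C\delta(g,h),\qquad\|\mu(g)-\sigma(g,\xi)\|\le C\delta(g,\xi).
\end{equation}
The action on $\bigwedge^2V$ gives
\begin{equation}\label{eq.gap}
\begin{gathered}
\gap(gh)\ge\gap(g)+\gap(h)-2\delta(g,h),\\
d(g\xi,g\xi')\le e^{\delta(g,\xi)+\delta(g,\xi')-\gap(g)}d(\xi,\xi').
\end{gathered}
\end{equation}
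We also have $\gap\le\ell$, $\delta(g,c)\le2\ell(g)$ and $|\gap(gh)-\gap(h)|\le4\ell(g)$. The map $\xi\mapsto e^{-\delta(g,\xi)}$ is $2$-Lipschitz, and the maps $\xi\mapsto g\xi$ and $\xi\mapsto\sigma(g,\xi)$ are $Ce^{C\ell(g)}$-Lipschitz. By discreteness, $\#\{\ga\in\Ga:\ell(\ga)\le T\}\le Ce^{CT}$.

\begin{lemma}\label{lem.al}
Let $a,c\in\End V$ be nonzero and $g\in G$. If
$$\delta(g,c)\le D,\qquad\min\{\delta(a,g),\delta(a,gc)\}\le D,\qquad\gap(g)\ge2D+2,$$
then $|\delta(a,g)-\delta(a,gc)|\le1$.
\end{lemma}
\begin{proof}
Rescale the three operators to have norm one. Then $g$ is within $e^{-\gap(g)}$ of a rank-one operator $b$ of norm one, and $\|abc\|=\|ab\|\|bc\|$. Hence $\bigl|\|agc\|-\|ag\|\|gc\|\bigr|\le3e^{-\gap(g)}$. Dividing by $\|gc\|$ gives
$$|e^{-\delta(a,gc)}-e^{-\delta(a,g)}|\le3e^{-D-2}<\tfrac12e^{-D}.$$
The larger of the two terms on the left is at least $e^{-D}$.
\end{proof}

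\begin{lemma}\label{lem.pert}
There exists $C>0$ such that, if $\Delta:=Ce^{C\ell(g)-\gap(h)}\le1$, then
$$d(\xi_{gh},g\xi_h),\qquad d(\eta_{gh},\eta_h),\qquad\|\mu(gh)-\mu(h)-\sigma(g,\xi_h)\|$$
are all at most $\Delta$.
\end{lemma}
\begin{proof}
In $V$, or in a representation attached to $\omega_\alpha$, write $h/\|h\|=v\otimes w+O(e^{-\gap(h)})$, where $v,w$ are unit vectors and $v$ spans the line of $\xi_h$. Then $gh/(\|h\|\|gv\|)$ is within $\|g\|\|g^{-1}\|e^{-\gap(h)}$ of a rank-one operator of norm one with image $\R gv$. Comparing norms gives the third bound, and comparing top singular directions gives the first. The same comparison for $h^{-1}g^{-1}$ gives the second.
\end{proof}

The following is a standard form of an observation of Abels-Margulis-Soifer \cite{AMS}.

\begin{lemma}\label{lem.ams}
There are a finite set $F_0\subset\Ga$ and $R_0>0$ such that, for all nonzero $a,b\in\End V$, some $f\in F_0$ satisfies $\delta(a,fb)\le R_0$ and $\delta(af,b)\le R_0$.
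\end{lemma}
\begin{proof}
Since $\Ga$ acts irreducibly on $V$, we have $afb\ne0$ for some $f\in\Ga$. Now use compactness of the unit sphere of $\End V$.
\end{proof}

\subsection*{Limit sets and the growth indicator}
The limit set $\La\subset\F$ is the unique minimal closed $\Ga$-invariant subset. The attracting flags $\ga^+$ of loxodromic elements are dense in it \cite{Ben1}. The group $\Ga$ contains a finitely generated Zariski dense subgroup \cite{Tits}. For any Zariski dense subgroup, the Jordan projections $\sigma(\ga,\ga^+)$ of its loxodromic elements generate a dense subgroup of $\fa$ \cite{Ben2}.

For $v\neq0$, $\psi_\Ga(v)/\|v\|$ is the infimum, over open cones containing $v$, of the abscissa of convergence of $\sum e^{-s\|\mu(\ga)\|}$ restricted to $\mu(\ga)$ in the cone. By Quint \cite{Q1}, $\psi_\Ga$ is homogeneous, concave and upper semicontinuous. It is nonnegative on $\mathcal L$, positive on $\inte\mathcal L$, and $-\infty$ outside $\mathcal L$. Moreover, for $\phi\in\fa^*$, the abscissa of convergence of
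\begin{equation}\label{eq.dir}
\sum_{\ga\in\Ga}e^{-\phi(\mu(\ga))-s\ell(\ga)}
\end{equation}
is the maximum of $\psi_\Ga-\phi$ on $\fa^+\cap\{2\rho=1\}$. So $\phi$ is tangent exactly when this abscissa is zero. In that case \eqref{eq.dir} is singular at $s=0$, by Landau's theorem on Dirichlet series with nonnegative coefficients.

A probability measure $\nu$ on $\F$ is \emph{$(\Ga,\psi)$-conformal} if $d\nu(\ga\xi)=e^{-\psi(\sigma(\ga,\xi))}d\nu(\xi)$ for all $\ga\in\Ga$. Its support contains $\La$. Such a measure exists whenever $\psi$ is tangent at a vector of $\inte\fa^+$ \cite[Theorem 8.4]{Q2}. The $K$-invariant probability measure $m_o$ is $(G,2\rho)$-conformal.

\section{The critical gap and aligned factorizations}\label{sec.fac}

For a tangent form $\psi$, put $W(\ga)=e^{-\psi(\mu(\ga))}$. Call $E\subset\Ga$ \emph{negligible} if $\sum_EW(\ga)e^{\e\ell(\ga)}<\infty$ for some $\e>0$.

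In Sections \ref{sec.fac}--\ref{sec.mix}, we assume that $\Ga_R$ is negligible. Every tangent form close to $\psi$ then has a critical gap. So does $\psi\circ\ii$, because $\Ga_R^{-1}=\Ga_R$.

\begin{lemma}\label{lem.fac}
For every $q\in(0,\frac12]$ there are $\e_q>0$ and a negligible set $E_q$ with the following property. Every $\ga\in\Ga\smallsetminus E_q$ satisfies $\gap(\ga)\ge\e_q\ell(\ga)$ and has at least $\e_q\ell(\ga)$ factorizations $\ga=gh$ in $\Ga$ with
$$\delta(g,h)\le R+2,\qquad\ell(g)\le q\ell(\ga),\qquad\gap(g),\gap(h)\ge\e_q\ell(\ga).$$
\end{lemma}
\begin{proof}
Among the factorizations $\ga=g_1h$ with $\delta(g_1,h)\le R+1$ and $\gap(g_1),\gap(h)\ge5R$, choose one with $\ell(g_1)$ minimal, and repeat with $h$ in place of $\ga$. Stop when there is no such factorization. Since $\ell(h)\le\ell(\ga)-1$, the process ends with $\ga=g_1\cdots g_k$ and $g_k\in\Ga_R$. Write $g_{\le j}=g_1\cdots g_j$ and $g_{>j}=g_{j+1}\cdots g_k$.

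We claim that every $g_j$ lies in $\Ga_R$. Suppose that $j<k$ and $g_j=g'g''$, with $\delta(g',g'')\le R$ and $\gap(g'),\gap(g'')\ge5R$. By \eqref{eq.coc}, $\delta(g'',g_{>j})\le2R+1$. Lemma \ref{lem.al} and \eqref{eq.gap} then give
$$\delta(g',g''g_{>j})\le R+1,\qquad\gap(g''g_{>j})\ge6R-2\ge5R.$$
As $\ell(g')<\ell(g_j)$, this contradicts minimality.

Next, for $k\ge2$ and $1\le j<k$,
\begin{equation}\label{eq.chain}
\delta(g_{\le j},g_{>j})\le R+2,\qquad\gap(g_{\le j})\ge j,\qquad\gap(g_{>j})\ge k-j,
\end{equation}
and $\gap(\ga)\ge k$. The last two bounds follow from \eqref{eq.gap} by downward induction. For the first two, assume them for $j-1$. Lemma \ref{lem.al} shows that $\delta(g_{\le j-1},g_j)$ and $\delta(g_{\le j-1},g_{>j-1})$ differ by at most one. By \eqref{eq.coc},
$$\delta(g_{\le j},g_{>j})=\delta(g_j,g_{>j})+\delta(g_{\le j-1},g_{>j-1})-\delta(g_{\le j-1},g_j)\le R+2,$$
and \eqref{eq.gap} gives $\gap(g_{\le j})\ge j-1+5R-2(R+3)\ge j$.

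Let $j=j(\ga)$ be the first index with $\ell(g_{\le j})\ge q\ell(\ga)$. Choose $a>0$ with $S:=\sum_{\Ga_R}We^{a\ell}<\infty$, and put $s=aq/4$. By \eqref{eq.add} and $\ell(g_{>j})\le\ell(\ga)$,
$$
W(\ga)e^{s\ell(\ga)}\le C^j\,e^{-2s\ell(\ga)}\,W(g_{>j})e^{-s\ell(g_{>j})}\prod_{i\le j}W(g_i)e^{a\ell(g_i)}.
$$
The sum of the left side over all $\ga$ with $j(\ga)\le\e\ell(\ga)$ is therefore at most
$$\sum_{j\ge1}\bigl(CSe^{-2s/\e}\bigr)^j\sum_{h\in\Ga}W(h)e^{-s\ell(h)},$$
which is finite for small $\e$. These $\ga$ thus form a negligible set. For all but finitely many other $\ga$, the factorizations $g_{\le i}\cdot g_{>i}$ with $j/3\le i\le2j/3$ are distinct and at least $j/4$ in number. By \eqref{eq.chain}, the lemma holds with $\e_q=\e/4$.
\end{proof}

We may enlarge $E_q$ by any finite set. Write $\e_0=\e_{1/2}$. The set $\{\gap<\e_0\ell\}$ is negligible, so $\psi>\psi_\Ga$ at nonzero vectors in the walls of $\fa^+$. Hence $\psi$ is tangent at a vector of $\inte\fa^+$, and a $(\Ga,\psi)$-conformal measure exists.

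\section{The transfer operator and the Poincar\'e series}\label{sec.op}

Fix a finite symmetric set $F_1\subset\Ga$ generating a Zariski dense subgroup, and put
$$R_*=\max\Bigl\{R+3,\ R_0+2\max_{F_1}\ell\Bigr\},\qquad m_*=3R_*+6,\qquad d_*=e^{-R_*-4}.$$
Let $\vartheta$ be the continuous function equal to $\frac12$ on $[0,R_*]$, to $0$ on $[R_*+1,\infty)$, and affine in between. Order $\Ga$ by a total order $\prec$ along which $\ell$ is nondecreasing. For $\eta\in\F$, set
$$
\chi_\ga(\eta)=\mathbf 1_{\{\gap(\ga)\ge m_*\}}\,\vartheta\bigl(\delta(\ga,\ga^{-1}\eta)\bigr),\qquad p_\ga(\eta)=\chi_\ga(\eta)\prod_{g\prec\ga}\bigl(1-\chi_g(\eta)\bigr).
$$
For every $T$, telescoping gives
\begin{equation}\label{eq.tel}
\sum_{\ell(g)\le T}p_g+\prod_{\ell(g)\le T}(1-\chi_g)=1.
\end{equation}
The product defining $p_\ga$ has at most $Ce^{C\ell(\ga)}$ factors, so $p_\ga$ is $Ce^{C\ell(\ga)}$-Lipschitz. Since $\chi_g\le\frac12$, we have $p_\ga(\ga\xi)>0$ if and only if
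$$\gap(\ga)\ge m_*\quad\text{and}\quad\delta(\ga,\xi)<R_*+1.$$
We call such pairs $(\ga,\xi)$ \emph{admissible}. For $z\in\fa^*\otimes\mathbb C$, define
$$L_zf(\xi)=\sum_{\ga\in\Ga}c_\ga^z(\xi)f(\ga\xi),\qquad c^z_\ga(\xi)=p_\ga(\ga\xi)e^{-z(\sigma(\ga,\xi))}.$$
Let $\Hol$ be the space of $\beta$-H\"older functions on $\F$, where $\beta$ is chosen below. Its norm $\|f\|_\beta$ is the sum of $\|f\|_\infty$ and the H\"older constant $[f]_\beta$ over pairs at distance at most $d_*$.

\begin{proposition}\label{prop.op}
There are $a>0$, $\beta\in(0,1)$ and a neighborhood $U\subset\fa^*$ of $\psi$ such that
\begin{equation}\label{eq.tail}
\sum_{\ga\in\Ga}\|p_\ga\|_\infty W(\ga)e^{a\ell(\ga)}<\infty,
\end{equation}
and $z\mapsto L_z$ is a holomorphic family of bounded operators on $\Hol$ for $\operatorname{Re}z\in U$. Moreover, $\sum_\ga\|c^z_\ga\|_\beta<\infty$.
\end{proposition}
\begin{proof}
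Let $\ga\notin E_{1/2}$ with $\ell(\ga)$ large, and let $(\ga,\xi)$ be admissible. For each factorization $\ga=gh$ given by Lemma \ref{lem.fac}, \eqref{eq.coc} bounds $\delta(h,\xi)$ by $2R_*$. Lemma \ref{lem.al} then gives $\delta(g,h\xi)\le R+3\le R_*$. Thus $\chi_g(\ga\xi)=\frac12$, and $g\prec\ga$. It follows that $\|p_\ga\|_\infty\le2^{-\e_0\ell(\ga)}$. Since $E_{1/2}$ is negligible, \eqref{eq.tail} holds.

On admissible pairs, $\sigma(\ga,\xi)=\mu(\ga)+O(1)$. Hence, for small $U$ and $\operatorname{Re}z\in U$,
$$\|c_\ga^z\|_\infty\le X_\ga:=C\|p_\ga\|_\infty W(\ga)e^{a\ell(\ga)/3}.$$
The Lipschitz constant of $c^z_\ga$ is at most $Y_\ga:=C(1+|z|)e^{C\ell(\ga)}$. The weighted arithmetic-geometric mean inequality gives
$$[c_\ga^z]_\beta\le2X_\ga^{1-\beta}Y_\ga^\beta\le2e^{a\ell(\ga)/3}X_\ga+2e^{-a(1-\beta)\ell(\ga)/(3\beta)}Y_\ga.$$
Composition with $\ga$ has norm at most $Ce^{C\beta\ell(\ga)}$ on $\Hol$. For small $\beta$, the series defining $L_z$ therefore converges in operator norm, locally uniformly in $z$.
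\end{proof}

Fix $f_2\in\Hol$. Whenever $\sum_\ga e^{-\operatorname{Re}z(\mu(\ga))}<\infty$, the Poincar\'e series
$$\Poi_z(f)=\sum_{\ga\in\Ga}e^{-z(\mu(\ga))}f(\xi_\ga)f_2(\eta_\ga)$$
is a bounded functional on $\Hol$.

\begin{proposition}[Renewal equation]\label{prop.ren}
After shrinking $U$, there is a holomorphic map $z\mapsto T_z\in\Hol^*$ on $U+i\fa^*$ such that $\Poi_z(f-L_zf)=T_z(f)$ whenever $\operatorname{Re}z\in U$ and $\Poi_z$ converges absolutely.
\end{proposition}
\begin{proof}
We will choose $q$ small, and then $U$ small. For $g,h\in\Ga$ and $\ga=gh$, put
\begin{align*}
A(g,h)&=p_g(\xi_\ga)\,e^{-z(\mu(\ga))}f(\xi_\ga)f_2(\eta_\ga),\\
B(g,h)&=p_g(g\xi_h)\,e^{-z(\mu(h)+\sigma(g,\xi_h))}f(g\xi_h)f_2(\eta_h),
\end{align*}
and let $\bar p(\ga)=\prod_{\ell(g)\le q\ell(\ga)}(1-\chi_g(\xi_\ga))$. By \eqref{eq.tel},
$$\Poi_z(f-L_zf)=\sum_\ga\bar p(\ga)e^{-z(\mu(\ga))}f(\xi_\ga)f_2(\eta_\ga)+\sum_{\ell(g)\le q\ell(gh)}A(g,h)-\sum_{g,h}B(g,h).$$
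We split the right side into four series. Each will converge in $\Hol^*$, locally uniformly on $U+i\fa^*$, and $T_z$ is their sum.

\emph{(a) The terms containing $\bar p$.} We have $\delta(\ga,\ga^{-1}\xi_\ga)=0$. So \eqref{eq.coc} gives $\delta(g,g^{-1}\xi_\ga)\le\delta(g,h)$ whenever $\ga=gh$. By Lemma \ref{lem.fac}, $\bar p(\ga)\le2^{-\e_q\ell(\ga)}$ outside a negligible set. The series converges for small $U$.

\emph{(b) The differences $A-B$, for $\ell(g)\le q\ell(\ga)$ and $\gap(h)\ge\e_0\ell(h)/2$.} Here $\gap(h)\ge\e_0\ell(\ga)/4$. For small $q$, Lemma \ref{lem.pert} applies, with finitely many exceptions, with $\Delta\le Ce^{(Cq-\e_0/4)\ell(\ga)}$. Using the Lipschitz bound for $p_g$, we obtain
$$|A-B|\le C(1+|z|)\,\|f\|_\beta\,\bigl|e^{-z(\mu(\ga))}\bigr|\,e^{(Cq-\beta\e_0/4)\ell(\ga)}.$$
For each $\ga$ there are at most $Ce^{Cq\ell(\ga)}$ choices of $g$. The constants in the exponents do not depend on $q$. We fix $q$ small compared with $\beta\e_0$, and the series converges for small $U$.

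\emph{(c) The remaining terms $A$.} For these,
$$\gap(\ga)\le\gap(h)+4\ell(g)<\e_0\ell(\ga),$$
provided $q$ is small compared with $\e_0$. So $\ga$ lies in a negligible set. Since $\sum_gp_g\le1$, the series converges for small $U$.

\emph{(d) The remaining terms $B$.} Given $\e>0$, for small $U$ we have
$$|B|\le C\|f\|_\infty\,\|p_g\|_\infty W(g)W(h)\,e^{\e(\ell(g)+\ell(h))}.$$
The terms with $\gap(h)<\e_0\ell(h)/2$ are summable by \eqref{eq.tail} and negligibility. In the other terms $\ell(g)>q\ell(gh)$, so $\ell(h)\le(1+1/q)\ell(g)$ and
$$e^{\e(\ell(g)+\ell(h))}\le e^{\e(3+2/q)\ell(g)}e^{-\e\ell(h)}.$$
These are summable by \eqref{eq.tail} when $\e(3+2/q)\le a$.
\end{proof}

\section{The spectrum and the growth indicator}\label{sec.spec}

\begin{lemma}\label{lem.adm}
Admissible pairs have the following properties.
\begin{enumerate}
\item If $(\ga,\xi)$ is admissible and $d(\xi,\xi')\le d_*$, then $d(\ga\xi,\ga\xi')\le\frac12d(\xi,\xi')$. Moreover, $\dist(\ga\xi,\La)\le\frac12\dist(\xi,\La)$ for every admissible pair.
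\item For every $\xi\in\F$, the closure of $\{\ga\xi:(\ga,\xi)\text{ admissible}\}$ contains $\La$.
\item Let $\zeta\in\fa^*$ and $f:\La\to\mathbb C\smallsetminus\{0\}$. If $f(\ga\xi)=e^{i\zeta(\sigma(\ga,\xi))}f(\xi)$ for all admissible pairs with $\xi\in\La$, then $\zeta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\delta(\ga,\xi')\le R_*+2$, so the first claim follows from \eqref{eq.gap}. It implies the second when $\dist(\xi,\La)\le d_*$. Otherwise, Lemma \ref{lem.ams} gives $\xi'\in\La$ with $\delta(\ga,\xi')\le R_0$, and \eqref{eq.gap} gives $d(\ga\xi,\ga\xi')\le d_*/2$.

(2) Let $g\in\Ga$ be loxodromic. Choose $f_n\in F_0$ such that $\ga_n=g^nf_n$ satisfies $\delta(\ga_n,\xi)\le R_0$. Then $\gap(\ga_n)\to\infty$, so $(\ga_n,\xi)$ is admissible for large $n$. By \eqref{eq.gap}, $d(\ga_n\xi,\xi_{\ga_n})\to0$. By Lemma \ref{lem.pert}, $\xi_{\ga_n}\to g^+$.

(3) Let $s\in F_1$ and $\xi\in\La$. As in (2), choose $\ga$ with $\gap(\ga)$ large and $\delta(\ga,s\xi)\le R_0$. By \eqref{eq.coc}, $\delta(\ga s,\xi)\le R_0+2\ell(s)\le R_*$. Thus $(\ga,s\xi)$ and $(\ga s,\xi)$ are both admissible, and the cocycle identity gives the relation for $(s,\xi)$. It therefore holds for all $\xi\in\La$ and all $\ga$ in the group generated by $F_1$. Taking $\xi=\ga^+$, we find that $e^{i\zeta}$ is trivial on a dense subgroup of $\fa$.
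\end{proof}

\begin{proposition}\label{prop.spec}
The number $1$ is an isolated, algebraically simple eigenvalue of $L:=L_\psi$ on $\Hol$, with an eigenfunction $H>0$. There is a unique $(\Ga,\psi)$-conformal measure $\nu$, and $L^*\nu=\nu$. For $\zeta\in\fa^*\smallsetminus\{0\}$, the operator $I-L_{\psi+i\zeta}$ is invertible.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.adm}(2), $L1>0$ everywhere, so $\lambda_0:=\lim\|L^n1\|_\infty^{1/n}$ is positive. Let $z\in\psi+i\fa^*$ and $d(\xi,\xi')\le d_*$. Lemma \ref{lem.adm}(1), the bound $\sum\|c_\ga^z\|_\beta<\infty$ and induction on $n$ give
$$|L_z^nf(\xi)-L_z^nf(\xi')|\le\bigl(2^{-\beta n}L^n1(\xi)[f]_\beta+C_n\|f\|_\infty\bigr)d(\xi,\xi')^\beta.$$
Since $\Hol$ embeds compactly in $C(\F)$, Hennion's theorem \cite{Hen} bounds the essential spectral radius of $L_z$ by $2^{-\beta}\lambda_0$. All eigenvalues have modulus at most $\lambda_0$, and $L$ has spectral radius $\lambda_0$.

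The resolvent of $L$ thus has a pole on the circle $|t|=\lambda_0$. For $|t|>\lambda_0$, we have $|(t-L)^{-1}f|\le\|f\|_\infty(|t|-L)^{-1}1$. So $(t-L)^{-1}1$ has a pole at $t=\lambda_0$. Its leading coefficient is a nonzero function $H\ge0$ with $LH=\lambda_0H$.

If $f\in\Hol$ vanishes on $\La$, Lemma \ref{lem.adm}(1) gives $\|L_z^nf\|_\infty\le C2^{-\beta n}\|L^n1\|_\infty$. Hence
\begin{equation}\label{eq.van}
\text{if $L_zf=\lambda_0f$ and $f|_\La=0$, then $f=0$.}
\end{equation}
If $H(\xi)=0$ for some $\xi$, then $H$ vanishes on $\La$ by Lemma \ref{lem.adm}(2). So $H>0$.

Let $\nu$ be any $(\Ga,\psi)$-conformal measure. A change of variables gives
$$\nu(Lf)=\int f\sum_\ga p_\ga\,d\nu.$$
Taking $f=H$ shows that $\lambda_0\le1$. If $\lambda_0<1$, then $T_z((I-L_z)^{-1}1)$, with $f_2=1$, continues \eqref{eq.dir} for $\phi=\psi$ holomorphically through $s=0$. This contradicts Landau's theorem. Hence $\lambda_0=1$. It follows that $\sum p_\ga=1$ almost everywhere for $\nu$, and $L^*\nu=\nu$.

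Put $\pi_\ga(\xi)=c^\psi_\ga(\xi)H(\ga\xi)/H(\xi)$, so that $\sum_\ga\pi_\ga(\xi)=1$. Suppose that $L_{\psi+i\zeta}(Hf)=Hf$ with $f\ne0$, that is,
$$f(\xi)=\sum_\ga\pi_\ga(\xi)e^{-i\zeta(\sigma(\ga,\xi))}f(\ga\xi).$$
Apply this at a maximum point of $|f|$. By Lemma \ref{lem.adm}(2), $|f|=\|f\|_\infty$ on $\La$. Equality in the triangle inequality then gives the relation in Lemma \ref{lem.adm}(3), so $\zeta=0$. This proves the last assertion. For $\zeta=0$, the relation and Lemma \ref{lem.adm}(2) show that $f$ is constant on $\La$, hence constant by \eqref{eq.van}. There is no Jordan block, because $L^*\nu=\nu$ and $\nu(H)>0$. Simplicity implies that $\nu$ is unique.
\end{proof}

Normalize $\nu(H)=1$. For $z$ near $\psi$, let $\lambda(z)$ be the holomorphic family of simple eigenvalues with $\lambda(\psi)=1$. The rest of the spectrum stays away from $1$. First-order perturbation theory gives $d\lambda_\psi(w)=-w(u_0)$, where
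$$u_0=\int\sum_\ga\pi_\ga(\xi)\sigma(\ga,\xi)\,H(\xi)\,d\nu(\xi)\in\fa.$$
On admissible pairs, $2\rho(\sigma(\ga,\xi))\ge m_*-R_*-1>0$. Thus $2\rho(u_0)>0$.

\begin{lemma}\label{lem.var}
If $0\ne w\in\fa^*$ and $w(u_0)=0$, then $D^2\lambda(\psi)(w,w)>0$.
\end{lemma}
\begin{proof}
Write $\mathbb E_\xi$ for the average over $\ga$ with weights $\pi_\ga(\xi)$. The function $\mathbb E_\xi[w(\sigma(\ga,\xi))]$ belongs to $\Hol$ and has mean zero for $H\nu$. By Proposition \ref{prop.spec}, it equals $f(\xi)-\mathbb E_\xi[f(\ga\xi)]$ for some real $f\in\Hol$. Put
$$Y(\ga,\xi)=w(\sigma(\ga,\xi))+f(\ga\xi)-f(\xi),$$
so that $\mathbb E_\xi Y=0$. The operator $L_{\psi+tw}$ is conjugate to $\varphi\mapsto\mathbb E_\xi[e^{-tY}\varphi(\ga\xi)]$, which sends $1$ to $1+\frac{t^2}2\mathbb E_\xi Y^2+O(t^3)$. Pairing with its eigenfunctional gives
$$D^2\lambda(\psi)(w,w)=\int\mathbb E_\xi Y^2\,H\,d\nu.$$
If this vanishes, then $Y=0$ on all admissible pairs with $\xi\in\La$. Lemma \ref{lem.adm}(3), applied to $e^{-if}$, gives $w=0$.
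\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gi}]
Part (3) follows from Proposition \ref{prop.spec}, applied to $\psi$ and $\psi\circ\ii$.

Let $\mathcal D=\{\phi\in\fa^*:\phi\ge\psi_\Ga\}$. This is a closed convex set whose boundary consists of the tangent forms, and $\psi_\Ga(v)=\inf_{\phi\in\mathcal D}\phi(v)$. If $\phi\in\partial\mathcal D$ is close to $\psi$, then $\lambda(\phi)=1$. Otherwise $I-L_\phi$ would be invertible, and Proposition \ref{prop.ren} would again contradict Landau's theorem. Both $\partial\mathcal D$ and $\{\lambda=1\}$ are continuous graphs in the direction $2\rho$ near $\psi$, so they coincide there.

Thus $\partial\mathcal D$ is analytic near $\psi$, with inner normal $u_0$. Its second fundamental form is definite by Lemma \ref{lem.var}. A form $\phi\in\partial\mathcal D$ agrees with $\psi_\Ga$ at $v\neq0$ exactly when $v$ is an inner normal at $\phi$. So the contact set of $\psi$ is $\R_{>0}u_0$. The Gauss map is a local diffeomorphism, so the contact rays of nearby tangent forms fill an open cone contained in $\mathcal L$. This proves (1) and the openness of $\mathcal C_\Ga$.

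Fix $u\in\R_{>0}u_0$. Since $u\in\inte\mathcal L$, we have $\psi(u)>0$. Put $\hat\psi=\psi/\psi(u)$ and use the coordinates
\begin{equation}\label{eq.coord}
z=\psi+s\hat\psi+w,\qquad w(u)=0.
\end{equation}
Near $\psi$, the equation $\lambda(z)=1$ reads $s=\mathsf s(w)$, where $\mathsf s$ is holomorphic and
$$\mathsf s(w)=\tfrac12\mathsf B(w,w)+O(|w|^3).$$
By Lemma \ref{lem.var}, $\mathsf B$ is positive definite on real $w$. For small $y\in\ker\psi$,
$$\psi_\Ga(u+y)=\psi(u)+\min_w\bigl(\mathsf s(w)+w(y)\bigr),$$
with $w$ real and small. This Legendre transform is analytic, which proves (2), with $Q_u(y)=\frac12\mathsf B^{-1}(y,y)$.
\end{proof}

\section{The local limit theorem and Haar local mixing}\label{sec.mix}

By Theorem \ref{thm.gi}, $\psi>0$ on $\mathcal L\smallsetminus\{0\}$. Hence $\psi(\mu(\ga))\ge c\ell(\ga)-C$, and $\Poi_z$ converges absolutely when $\operatorname{Re}z=\psi+s\hat\psi$ with $s>0$.

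\begin{proof}[Proof of Theorem \ref{thm.llt}]
Let $f_1,f_2\in\Hol$ be nonnegative. Let $\mathsf M$ be the measure on $\fa$ that has, for each $\ga$, an atom of mass $W(\ga)f_1(\xi_\ga)f_2(\eta_\ga)$ at $\mu(\ga)$. By Propositions \ref{prop.ren} and \ref{prop.spec}, the function
$$\Poi(z):=\Poi_z(f_1)=T_z\bigl((I-L_z)^{-1}f_1\bigr)$$
extends holomorphically near each $\psi+i\zeta$ with $\zeta\ne0$. Near $\psi$, in the coordinates \eqref{eq.coord},
\begin{equation}\label{eq.pole}
\Poi(z)=\frac{\mathsf A(w)}{s-\mathsf s(w)}+\text{a holomorphic function},
\end{equation}
with $\mathsf A$ holomorphic.

The spectral projection of $L$ is $f\mapsto\nu(f)H$. So $\mathsf A(0)$ is $\nu(f_1)$ times a number depending only on $f_2$. Replacing $\ga$ by $\ga^{-1}$ exchanges $f_1$ with $f_2$ and $\psi$ with $\psi\circ\ii$. Therefore
$$\mathsf A(0)=\kappa_0\,\nu(f_1)\nu_\ii(f_2)$$
for a constant $\kappa_0\geq0$. Landau's theorem, with $f_1=f_2=1$, gives $\kappa_0>0$. Also \eqref{eq.pole} implies $\mathsf M\{\hat\psi\le T\}=O(T)$, so Schwartz functions are $\mathsf M$-integrable.

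Let $\varphi(y)=\int\hat\varphi(\zeta)e^{-i\zeta(y)}d\zeta$ with $\hat\varphi\in C_c^\infty(\fa^*)$. Then
$$\int\varphi(y-v_t)\,d\mathsf M(y)=\lim_{\e\downarrow0}\int\hat\varphi(\zeta)e^{i\zeta(v_t)}\Poi(\psi+\e\hat\psi+i\zeta)\,d\zeta.$$
Use a partition of unity in $\zeta$. The holomorphic terms contribute $O(t^{-n})$ for every $n$, by integration by parts. It remains to treat the pole in \eqref{eq.pole}, and we may assume that $\hat\varphi$ is supported where $\operatorname{Re}\mathsf s(iw)\le-c|w|^2$.

Write $\zeta=\zeta_0\hat\psi+w$ and $\varphi_1(b,w)=\int\hat\varphi(\zeta)e^{ib\zeta_0}d\zeta_0$. This function decays rapidly in $b$, uniformly in $w$. Since
$$\frac1{\e+i\zeta_0-\mathsf s(iw)}=\int_0^\infty e^{-b(\e+i\zeta_0-\mathsf s(iw))}db,$$
the contribution of the pole is
$$\int\mathsf A(iw)\,e^{i\sqrt t\,w(v)}\int_0^\infty e^{b\,\mathsf s(iw)}\varphi_1(t-b,w)\,db\,dw.$$
The range $b\le t/2$ contributes $O(t^{-n})$. In the remaining range, $|e^{b\,\mathsf s(iw)}|\le e^{-ct|w|^2/2}$. Replace $b$ by $t-b$ and $w$ by $w/\sqrt t$. By dominated convergence,
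$$t^{\frac{r-1}2}\int\varphi(y-v_t)\,d\mathsf M(y)\longrightarrow2\pi\hat\varphi(0)\,\mathsf A(0)\int e^{iw(v)-\mathsf B(w,w)/2}dw.$$
The limit equals $\kappa_ue^{-Q_u(v)}\nu(f_1)\nu_\ii(f_2)\int\varphi$, where $\kappa_u>0$ does not depend on $v$, $\varphi$, $f_1$ or $f_2$.

Take $\varphi\ge0$ of this type, positive on a given compact set, and apply the result to $\varphi e^{i\zeta}$ for all $\zeta$. By L\'evy's continuity theorem, the limit formula extends to all $\varphi\in C_c(\fa)$. Uniform approximation by linear combinations of products $f_1f_2\varphi$ proves the theorem, since $W(\ga)=e^{-t\psi(u)}e^{-\psi(\mu(\ga)-v_t)}$.
\end{proof}

\subsection*{The BMS, BR and Haar measures}
Let $\F^{(2)}=G(e^+,e^-)$. The Hopf parametrization $gM\mapsto(ge^+,ge^-,\sigma(g,e^+))$ identifies $G/M$ with $\F^{(2)}\times\fa$, and
$$g(\xi,\eta,b)a_v=(g\xi,g\eta,b+\sigma(g,\xi)+v).$$
The Gromov product $\Gr(ge^+,ge^-)=\sigma(g,e^+)+\ii\sigma(g,e^-)$ is a well-defined $K$-invariant function on $\F^{(2)}$. With $\Gr=\Gr(\xi,\eta)$, put
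\begin{align*}
dx&=e^{2\rho(\Gr)}dm_o(\xi)\,dm_o(\eta)\,db,\\
dm^{\BMS}&=e^{\psi(\Gr)}d\nu(\xi)\,d\nu_\ii(\eta)\,db,\\
dm^{\BR}&=e^{2\rho(b)+\psi(\Gr-b)}dm_o(\xi)\,d\nu_\ii(\eta)\,db,\\
dm^{\BR_*}&=e^{\psi(b)+2\rho(\Gr-b)}d\nu(\xi)\,dm_o(\eta)\,db.
\end{align*}
These are the $\Ga$-invariant measures of \cite[Section 4]{ELO2} for $\theta=\Pi$. Every $f\in C_c(\Ga\backslash G/M)$ has the form $\sum_\ga\tilde f\circ\ga$ with $\tilde f\in C_c(G/M)$, and the integral of $f$ is defined to be that of $\tilde f$.

Suppose that $\gap(g)\to\infty$, while $(\xi,\eta_g)$ stays in a compact subset of $\F^{(2)}$. Then
\begin{equation}\label{eq.iw}
d(g\xi,\xi_g)\to0,\qquad\sigma(g,\xi)-\mu(g)+\Gr(\xi,\eta_g)\to0.
\end{equation}
Indeed, by $K$-invariance we may take $g=\exp\mu(g)$ and $\xi=ne^+$, where $n$ lies in a compact subset of the unipotent group opposite to $N$. Then $gng^{-1}\to e$ and $\Gr(ne^+,e^-)=\sigma(n,e^+)$, and
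$$\sigma(g,\xi)=\sigma(gng^{-1},e^+)+\mu(g)-\sigma(n,e^+).$$

\begin{proof}[Proof of Theorem \ref{thm.mix}]
Let $(\phi,\nu_1,\nu_2)$ be $(2\rho,m_o,m_o)$ or $(\psi,\nu,\nu_\ii)$, and let $I_t$ be the corresponding correlation. Unfold the integral, and in the term indexed by $\ga$ write the first Hopf coordinate as $\ga\xi$. This gives
\begin{multline*}
I_t=\sum_\ga\int e^{\phi(\Gr(\ga\xi,\eta)-\sigma(\ga,\xi))}\tilde f_1\bigl(\xi,\ga^{-1}\eta,b+v_t-\sigma(\ga,\xi)\bigr)\\
\times\tilde f_2(\ga\xi,\eta,b)\,d\nu_1(\xi)\,d\nu_2(\eta)\,db.
\end{multline*}
Define $\Phi\in C_c(\F\times\F\times\fa)$ by
\begin{multline*}
\Phi(\xi',\eta',y)=\int e^{\phi(\Gr(\xi',\eta)+\Gr(\xi,\eta')-y)}\tilde f_1\bigl(\xi,\eta',b-y+\Gr(\xi,\eta')\bigr)\\
\times\tilde f_2(\xi',\eta,b)\,d\nu_1(\xi)\,d\nu_2(\eta)\,db.
\end{multline*}
We compare the $\ga$-term of $e^{\phi(v_t)}I_t$ with $\Phi(\xi_\ga,\eta_\ga,\mu(\ga)-v_t)$.

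Suppose that either integrand is nonzero and $t$ is large. We claim that $\mu(\ga)=v_t+O(1)$, and that $(\xi,\eta_\ga)$ and $(\xi_\ga,\eta)$ lie in a fixed compact subset of $\F^{(2)}$. For the second integrand this is immediate. For the first, $\ga=g_2a_{v_t}g_1^{-1}$ with $g_1,g_2$ bounded, $g_1e^+=\xi$ and $g_2e^-=\eta$, and the claim follows from Lemma \ref{lem.pert}.

Since $u\in\inte\fa^+$, we have $\gap(\ga)\to\infty$. By \eqref{eq.iw} for $\ga$ and $\ga^{-1}$, the two terms differ by $o(1)$, uniformly in $\ga$. By Theorem \ref{thm.llt}, there are $O(t^{-(r-1)/2}e^{\psi(v_t)})$ nonzero terms, and
$$t^{\frac{r-1}2}e^{(\phi-\psi)(v_t)}I_t\longrightarrow\kappa_ue^{-Q_u(v)}\int\Phi(\xi',\eta',y)e^{\psi(y)}d\nu(\xi')\,d\nu_\ii(\eta')\,dy.$$
After the substitution $b'=b-y+\Gr(\xi,\eta')$, the last integral is the product of
\begin{gather*}
\int\tilde f_1(\xi,\eta',b')\,e^{\phi(b')+\psi(\Gr(\xi,\eta')-b')}d\nu_1(\xi)\,d\nu_\ii(\eta')\,db',\\
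\int\tilde f_2(\xi',\eta,b)\,e^{\psi(b)+\phi(\Gr(\xi',\eta)-b)}d\nu(\xi')\,d\nu_2(\eta)\,db.
\end{gather*}
The two choices of $(\phi,\nu_1,\nu_2)$ give the two assertions.
\end{proof}

\section{The critical gap for convex cocompact groups}\label{sec.cc}

We no longer assume a critical gap. Let $\tau$ be an irreducible representation of $G$ on a real vector space $E$, with highest weight $\chi$. Suppose that $\Ga$ preserves a properly convex open set $\Omega\subset\PP(E)$, and that:
\begin{enumerate}
\item[(C1)] $\Ga$ acts properly on $\Omega$, and cocompactly on a nonempty closed convex subset $\Omega_0\subset\Omega$;
\item[(C2)] some $\ga_0\in\Ga$ is proximal in $E$, and its attracting point $x_0$ satisfies $(x_0,y)\subset\Omega$ for all $y\in\overline\Omega\smallsetminus\{x_0\}$.
\end{enumerate}
Let $\theta$ be the set of $\alpha\in\Pi$ for which $\omega_\alpha$ occurs in $\chi+\chi\circ\ii$.

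\begin{theorem}\label{thm.cc}
Under these assumptions, tangent forms satisfying \eqref{eq.sign} exist, and each has a critical gap.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.ex}, given Theorem \ref{thm.cc}]
In case (1), take an irreducible representation $E_0$ with highest weight line $\R v_0$, whose highest weight involves exactly the $\omega_\alpha$ with $\alpha\in\theta$. Let $E\subset\operatorname{Sym}^2E_0$ be the span of $Gv_0^2$. It is irreducible. The convex cone generated by $Gv_0^2$ consists of positive semidefinite tensors, so $G$ preserves a properly convex open subset of $\PP(E)$. The action of $\Ga$ on $\PP(E)$ has finite kernel and is projective Anosov \cite[Proposition 4.3]{GW}. By \cite[Theorem 1.4]{DGK} (see also \cite{Zim2}), a projective Anosov group preserving a properly convex open set satisfies (C1) for some strictly convex $\Omega$. Then (C2) holds for any loxodromic element.

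In case (2), take $E=\R^d$ and $\Omega_0=\Omega$. The group $\Ga$ is Zariski dense by \cite{Ben3}. By \cite[Theorem 1.4]{Zim1}, it contains a biproximal element whose attracting and repelling points are not joined by a finite chain of segments in $\partial\Omega$. This element satisfies (C2) by \cite[Proposition 6.3]{Isl}.
\end{proof}

\subsection*{Shadows}
Let $d_\Omega$ be the Hilbert metric, normalized as the logarithm of the cross ratio. Fix $o=[v_o]\in\Omega_0$ and put $|\ga|=d_\Omega(o,\ga o)$. Consider the norm on $E$ whose unit ball is the order interval $[-v_o,v_o]$ of the cone over $\Omega$. For this norm, $\|\tau(\ga)\|=\|\tau(\ga)v_o\|$ and $|\ga|=\log(\|\tau(\ga)\|\|\tau(\ga)^{-1}\|)$. Hence
\begin{equation}\label{eq.hil}
|\ga|=(\chi+\chi\circ\ii)(\mu(\ga))+O(1).
\end{equation}
By (C1), $|\cdot|$ is comparable to a word length, and so $c\ell-C\le|\cdot|\le C\ell+C$. It follows that the multiple of $\chi+\chi\circ\ii$ by its critical exponent is a tangent form satisfying \eqref{eq.sign}.

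Fix any tangent form $\psi$ satisfying \eqref{eq.sign}. Let $\gap_E(g)$ be the logarithm of the ratio of the first two singular values of $\tau(g)$. Suppose that $|g|+|h|-|gh|\le D$. Each $\omega_\alpha$ is nonnegative on $\mu(g)+\mu(h)-\mu(gh)$, and by \eqref{eq.hil} it is bounded when $\alpha\in\theta$. Therefore
\begin{equation}\label{eq.sub}
\begin{gathered}
W(gh)\le C_DW(g)W(h),\qquad\|\tau(g)\|\|\tau(h)\|\le C_D\|\tau(gh)\|,\\
\gap_E(gh)\ge\gap_E(g)+\gap_E(h)-C_D.
\end{gathered}
\end{equation}
The first inequality is the only use of the sign condition.

Let $Z$ be the closure of $\Ga o$ in $\overline\Omega$. Define $O_\varrho(g)$ to be the set of $y\in Z$ such that $[o,y]$ meets the closed $\varrho$-ball around $go$. It is closed and lies in the interior of $O_{\varrho+1}(g)$ in $Z$. Shadows have the following properties.
\begin{enumerate}
\item[(S1)] If $gho\in O_\varrho(g)$, then $|g|+|h|-|gh|\le2\varrho$ and $O_\varrho(gh)\subset O_{2\varrho}(g)$.
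\item[(S2)] If $O_\varrho(g)\cap O_\varrho(\ga)\ne\emptyset$ and $|\ga|\ge|g|+2\varrho$, then $\ga o\in O_{2\varrho}(g)$.
\item[(S3)] A point lies in at most $C_{\varrho,D}$ shadows $O_\varrho(g)$ with $|g|$ in a given interval of length $D$.
\item[(S4)] The diameter of $O_\varrho(g)$ in $\PP(E)$ is at most $C_\varrho e^{-\gap_E(g)}$.
\end{enumerate}
Properties (S1) and (S2) hold because the Hausdorff distance between $[o,y]$ and $[o,y']$ is at most $d_\Omega(y,y')$. To see this, choose lifts of $y,y'$ with $v\le v'\le e^{d_\Omega(y,y')}v$, and add multiples of $v_o$. Property (S3) follows from (C1). For (S4), \eqref{eq.sub} shows that $\tau(g)$ expands the line $ho$ by at least $c\|\tau(g)\|$ when $gho\in O_{\varrho+1}(g)$. Now apply the analogue of \eqref{eq.gap} in $E$ and take closures.

Choose $\varrho_0$ such that $\Omega_0$ lies within $\varrho_0$ of $\Ga o$, and put
$$S_n=\{g\in\Ga:\ n-2\varrho_0\le|g|\le n+2\varrho_0\}.$$
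The shadows $O_{\varrho_0}(g)$, $g\in S_n$, cover $Z\cap\partial\Omega$.

\begin{lemma}\label{lem.ext}
There are a finite set $F\subset\Ga$ and constants $\varrho_1\ge\varrho_0$, $c>0$ such that, for all $g,h\in\Ga$, some $f\in F$ satisfies
$$gfho\in O_{\varrho_1}(g),\qquad\|gfh\|\ge c\|g\|\|h\|\quad\text{in }V.$$
In particular, $W(gfh)\asymp W(g)W(h)$.
\end{lemma}
\begin{proof}
By compactness, it suffices to show the following. Given $y,y'\in Z$ and nonzero $a,b\in\End V$, there is $f\in\Ga$ such that $[y,fy']$ meets $\Omega$ and $afb\ne0$. These conditions are open, and we apply them with $y=g^{-1}o$, $y'=ho$, $a=g$ and $b=h$.

Let $b_0$ be a limit point of $\ga_0^n/\|\ga_0^n\|$ in $\End V$. By Zariski density, there are $k,k'\in\Ga$ such that $kx_0\ne y$, $akb_0k'b\ne0$, and $k'y'$ is outside the repelling hyperplane of $\tau(\ga_0)$. Then $k\ga_0^nk'y'\to kx_0$. By (C2), $f=k\ga_0^nk'$ works for a suitable large $n$.
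\end{proof}

\subsection*{A measure on endomorphisms}
For $s>0$, let $\tilde\nu_s$ be the probability measure on $Z\times\PP(\End V)$ with an atom of mass proportional to $W(\ga)e^{-s|\ga|}$ at $(\ga o,[\ga])$, for each $\ga\in\Ga$. Let $\tilde\nu$ be a weak limit as $s\downarrow0$. Denote its marginals by $\nu_Z$ and $\upsilon$, and its conditional measures on $\PP(\End V)$ by $\upsilon_y$, $y\in Z$.

For $\varrho\ge\varrho_1$, $g\in\Ga$ and Borel $B\subset\PP(\End V)$,
\begin{equation}\label{eq.sh}
\nu_Z(O_\varrho(g))\ge cW(g),\qquad\tilde\nu(O_\varrho(g)\times gB)\le C_\varrho W(g)\upsilon(B).
\end{equation}
For the first bound, the map $h\mapsto gfh$ of Lemma \ref{lem.ext} has fibers of size at most $\#F$. So $\tilde\nu_s$ gives the closed set $O_{\varrho_1}(g)\times\PP(\End V)$ mass at least $cW(g)e^{-s|g|}$. For the second, (S1) and \eqref{eq.sub} give the corresponding inequality for $\tilde\nu_s$ on $O_{\varrho+1}(g)$. We test it on nonnegative continuous functions and pass to the limit on the interior of that shadow.

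Write $O(g)=O_{2\varrho_1}(g)$. Then $\nu_Z(O(g))\asymp W(g)$, and (S3) gives
\begin{equation}\label{eq.sph}
\sup_n\sum_{g\in S_n}W(g)<\infty.
\end{equation}
For $\varphi\in L^1(\nu_Z)$, put $\osc_g(\varphi)=\inf_{t\in\R}\int_{O(g)}|\varphi-t|\,d\nu_Z$.

\begin{lemma}\label{lem.osc}
For every real $\varphi\in L^1(\nu_Z)$, we have $\sum_{g\in S_n}\osc_g(\varphi)\to0$.
\end{lemma}
\begin{proof}
We first show that $\sum_{\gap_E(g)\le D}W(g)<\infty$ for every $D$, by an argument in the spirit of \cite{DOP}. Let $k$ be a power of $\ga_0$ with $\gap_E(k)$ much larger than $D$. For each $g$ with $\gap_E(g)\le D$, let $\tilde g=gfk$ be given by Lemma \ref{lem.ext}. By \eqref{eq.sub}, $\gap_E(\tilde g)\ge\gap_E(k)-C$.

Suppose that $O_{\varrho_1}(\tilde g)$ meets $O_{\varrho_1}(\tilde g')$ and $|g'|\ge|\tilde g|+4\varrho_1$. By (S1) and (S2), $g'o\in O_{4\varrho_1}(\tilde g)$. Then \eqref{eq.sub} gives $\gap_E(g')\ge\gap_E(k)-C>D$, a contradiction. By (S3), the shadows $O_{\varrho_1}(\tilde g)$ therefore have bounded multiplicity. Each has measure at least $c_kW(g)$, which proves the claim.

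For continuous $\varphi$, the lemma now follows from (S4) and \eqref{eq.sph}. The general case follows by approximation, since $\sum_{S_n}\osc_g(\varphi)\le C\|\varphi\|_{L^1}$ by (S3).
\end{proof}

We will use this as follows. Suppose that $g_n\in S_n$ and $\osc_{g_n}(\varphi)=o(W(g_n))$. For fixed $h\in\Ga$, let $f_n\in F$ be given by Lemma \ref{lem.ext} for $(g_n,h)$. The shadow $O_{\varrho_1}(g_nf_nh)$ lies in $O(g_n)$ and has measure at least $c_hW(g_n)$. Hence
\begin{equation}\label{eq.av}
\text{the averages of $\varphi$ over $O_{\varrho_1}(g_nf_nh)$ and $O(g_n)$ differ by $o(1)$.}
\end{equation}

\begin{lemma}\label{lem.prop}
For every proper subspace $V'\subset V$, we have $\upsilon\{a:\im a\subset V'\}=0$.
\end{lemma}
\begin{proof}
Suppose that $V'$ is a counterexample of minimal dimension, and put $\varphi(y)=\upsilon_y\{\im a\subset V'\}$. This function vanishes almost everywhere on $\Ga o$, since $\tilde\nu$ is carried by invertible operators above these isolated points. So $\sum_{S_n}\int_{O(g)}\varphi\,d\nu_Z\ge\int\varphi\,d\nu_Z>0$. By \eqref{eq.sph}, there is $c_0>0$ such that the $g\in S_n$ for which $\varphi$ has average at least $c_0$ on $O(g)$ have total weight bounded below. By Lemma \ref{lem.osc}, we can choose such elements $g_n$ with $\osc_{g_n}(\varphi)=o(W(g_n))$. Along a subsequence, $g_n^{-1}V'$ converges to a subspace $V''$.

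Fix $h\in\Ga$. By \eqref{eq.av} and \eqref{eq.sh}, for large $n$,
$$\upsilon\{\im a\subset(g_nf_nh)^{-1}V'\}\ge c_1,$$
where $c_1>0$ does not depend on $h$. Passing to the limit, we find $f\in F$ with $\upsilon\{\im a\subset h^{-1}f^{-1}V''\}\ge c_1$.

By minimality, distinct subspaces of dimension $\dim V'$ give sets with null intersection. Only finitely many subspaces $V_j$ of that dimension therefore have mass at least $c_1$. Thus $\Ga$ is covered by the finitely many Zariski closed sets $\{h:h^{-1}f^{-1}V''=V_j\}$. One of them is all of $G$, contradicting the irreducibility of $V$.
\end{proof}

\begin{lemma}\label{lem.deep}
For every $D$, we have $\sum_{g\in S_n,\,\gap(g)\le D}W(g)\to0$.
\end{lemma}
\begin{proof}
Suppose not. Apply Lemma \ref{lem.osc} to the functions $\varphi_j(y)=\upsilon_y(\phi_j)$, where $(\phi_j)$ is dense in $C(\PP(\End V))$. A diagonal argument gives, along a subsequence, elements $g_n\in S_n$ with $\gap(g_n)\le D$ and $\osc_{g_n}(\varphi_j)=o(W(g_n))$ for every $j$. We may assume that $g_n/\|g_n\|\to b$, where $b$ has rank at least two. We may also assume that the averages of $\upsilon_y$ over $O(g_n)$ converge to a probability measure $\upsilon_\infty$.

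Fix $h\in\Ga$, and pass to a further subsequence on which $f_n=f$ is constant. Then $\|bfh\|\ge c\|h\|$. By \eqref{eq.av}, the averages of $\upsilon_y$ over $O_{\varrho_1}(g_nfh)$ also converge to $\upsilon_\infty$. By \eqref{eq.sh}, they are images under $g_nfh$ of probability measures bounded by $C\upsilon$. Lemma \ref{lem.prop} gives $bfha\ne0$ for $\upsilon$-almost every $a$. We can therefore pass to the limit:
\begin{equation}\label{eq.lim}
\upsilon_\infty=(bfh)_*\upsilon^h\quad\text{for a probability measure }\upsilon^h\le C\upsilon,
\end{equation}
where $f\in F$ depends on $h$, but $C$ does not.

Let $h$ run through the powers of a loxodromic element. Along a subsequence, $bfh/\|h\|$ converges to a nonzero operator of rank one. Passing to the limit in \eqref{eq.lim} in the same way, we see that $\upsilon_\infty$ is carried by operators whose image is one fixed line. Now take $h=e$ in \eqref{eq.lim}. Since $bf$ has rank at least two, the preimage of that line under $bf$ is a proper subspace. It contains $\im a$ for $\upsilon^e$-almost every $a$, contradicting Lemma \ref{lem.prop}.
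\end{proof}

\begin{proposition}\label{prop.block}
For every $\e>0$ there exists $R'\ge3$ with the following property. For every $D$, all sufficiently large $n$, and all $\ga\in\Ga$, each of the sets
$$\{g\in S_n:\delta(\ga,g)>R'\text{ or }\gap(g)\le D\},\qquad\{g\in S_n:\delta(g,\ga)>R'\}$$
has total $W$-weight at most $\e$.
\end{proposition}
\begin{proof}
Lemma \ref{lem.prop} and compactness give
$$\omega(t):=\sup_{b\ne0}\upsilon\{a:\delta(b,a)>t\}\longrightarrow0\qquad(t\to\infty).$$
By \eqref{eq.sh}, there is $t_0$ such that, for every $g$, at least half of the mass of $\tilde\nu$ above $O(g)$ is carried by operators $ga$ with $\delta(g,a)\le t_0$. Let $R'\ge t_0$. If $\gap(g)\ge2R'+2$ and $\delta(\ga,g)>R'$, then Lemma \ref{lem.al} gives $\delta(\ga,ga)>R'-1$ for these operators. By (S3), the total weight of such $g\in S_n$ is at most $C\omega(R'-1)$. Together with Lemma \ref{lem.deep}, this handles the first set. For the second, take inverses and apply the same result to $\psi\circ\ii$, which also satisfies \eqref{eq.sign}.
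\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cc}]
Let $\e>0$, to be fixed below. Take $R'$ from Proposition \ref{prop.block}, put $R=R'+1$, and choose $n$ for $D=7R$.

Let $kn\le|\ga|<(k+1)n$ with $k\ge5$. For $1\le j\le k$, choose $\ga_j\in\Ga$ such that $\ga_jo$ is within $\varrho_0$ of the point of $[o,\ga o]$ at distance $jn$ from $o$. This writes $\ga=b_1\cdots b_kb_{k+1}$, where $\ga_j=b_1\cdots b_j$, $b_j\in S_n$ for $j\le k$, and $|b_{k+1}|\le n+\varrho_0$. By \eqref{eq.sub},
$$W(\ga)\le C_1^k\prod_{j=1}^{k+1}W(b_j),$$
with $C_1$ independent of $\e$ and $n$. Call $j\le k$ \emph{left bad} if $\delta(b_1\cdots b_{j-1},b_j)>R'$ or $\gap(b_j)\le7R$. Call it \emph{right bad} if $\delta(b_j,b_{j+1}\cdots b_{k+1})>R'$.

Suppose that neither $j$ nor $j+1$ is bad in either sense. Lemma \ref{lem.al}, with middle factor $b_{j+1}$, gives $\delta(\ga_j,\ga_j^{-1}\ga)\le R$. By \eqref{eq.gap}, both $\gap(\ga_j)$ and $\gap(\ga_j^{-1}\ga)$ are at least $5R$. So $\ga\notin\Ga_R$. Every $\ga\in\Ga_R$ therefore has at least $k/5$ left bad indices or at least $k/5$ right bad indices.

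Fix the set of left bad indices, and sum over $b_{k+1},b_k,\dots,b_1$ in this order. Each bad index contributes a factor at most $\e$, by Proposition \ref{prop.block}. Each other index $j\le k$ contributes at most a constant $C_2\ge1$, by \eqref{eq.sph}. For right bad indices, sum in the opposite order. We obtain
$$\sum_{\ga\in\Ga_R,\ kn\le|\ga|<(k+1)n}W(\ga)\le C_n\bigl(2C_1C_2\,\e^{1/5}\bigr)^k.$$
Choose $\e$ so that $2C_1C_2\e^{1/5}<1$. Since $\ell(\ga)\le Cn(k+1)$, the set $\Ga_R$ is negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).

\bibitem{Bab} M. Babillot, \emph{Th\'eorie du renouvellement pour des cha\^ines semi-markoviennes transientes}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem{Ben1} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

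\bibitem{Ben2} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires II}, Adv. Stud. Pure Math. 26 (2000).

\bibitem{Ben3} Y. Benoist, \emph{Convexes divisibles II}, Duke Math. J. 120 (2003).

\bibitem{Ben4} Y. Benoist, \emph{Convexes divisibles IV}, Invent. Math. 164 (2006).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{Bla} P.-L. Blayac, \emph{Patterson-Sullivan densities in convex projective geometry}, arXiv:2106.08089.

\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik, \emph{Ornstein-Zernike theory for finite range Ising models above $T_c$}, Probab. Theory Related Fields 125 (2003).

\bibitem{CS} M. Chow and P. Sarkar, \emph{Local mixing of one-parameter diagonal flows on Anosov homogeneous spaces}, Int. Math. Res. Not. (2023).

\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

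\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.

\bibitem{ELO1} S. Edwards, M. Lee and H. Oh, \emph{Anosov groups: local mixing, counting and equidistribution}, Geom. Topol. 27 (2023).

\bibitem{ELO2} S. Edwards, M. Lee and H. Oh, \emph{Haar local mixing for transverse subgroups}, arXiv:2611.20681.

\bibitem{ELO3} S. Edwards, M. Lee and H. Oh, \emph{Local limit theorems and counting for transverse subgroups}, arXiv:2611.20668.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{GL} Y. Guivarc'h and \'E. Le Page, \emph{Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions}, Ann. Inst. H. Poincar\'e Probab. Statist. 52 (2016).

\bibitem{GR} Y. Guivarc'h and A. Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete 69 (1985).

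\bibitem{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{Isl} M. Islam, \emph{Rank one Hilbert geometries}, arXiv:1912.13013.

\bibitem{KOP} D. M. Kim, H. Oh and W. Pan, \emph{Higher-rank local mixing for cusped positive representations}, arXiv:2610.12254.

\bibitem{KOZ} D. M. Kim, H. Oh and A. Zimmer, \emph{Strict concavity of the growth indicator function for relatively Anosov groups}, arXiv:2607.13760.

\bibitem{KZ} D. M. Kim and A. Zimmer, \emph{Measurable boundary maps and Patterson-Sullivan measures for non-Borel Anosov groups on the Furstenberg boundary}, arXiv:2603.28694.

\bibitem{Q1} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).

\bibitem{Q2} J.-F. Quint, \emph{Mesures de Patterson-Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002).

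\bibitem{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Sam} A. Sambarino, \emph{The orbital counting problem for hyperconvex representations}, Ann. Inst. Fourier 65 (2015).

\bibitem{ST} B. Schapira and S. Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{Thi} X. Thirion, \emph{Propri\'et\'es de m\'elange du flot des chambres de Weyl des groupes de Ping-Pong}, Bull. Soc. Math. France 137 (2009).

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{Wen} R. Wen, \emph{Finiteness of Bowen-Margulis-Sullivan measure for Gromov-Patterson-Sullivan systems}, arXiv:2604.03982.

\bibitem{Zim1} A. Zimmer, \emph{A higher rank rigidity theorem for convex real projective manifolds}, arXiv:2001.05584.

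\bibitem{Zim2} A. Zimmer, \emph{Projective Anosov representations, convex cocompact actions, and rigidity}, arXiv:1704.08582.

\end{thebibliography}

\end{document}
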